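\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\NT}{\mathbf N}
\newcommand{\VT}{\mathbf V}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\mathsf T}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Gram matrices of generic quadratic forms]{Khintchine's theorem and optimal density for Gram matrices of generic indefinite quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
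The Gram matrices of the integral bases with respect to an irrational indefinite quadratic form in $n\ge3$ variables are dense among the symmetric matrices of the same signature and determinant. Ghosh, Gorodnik and Nevo predicted the best rate at which a prescribed matrix can be approximated in this way, and proved that almost every ternary form attains it.

We prove that the predicted rate is attained in every dimension and signature, for every target, and for every lattice in $\SL_n(\RR)$. More precisely, we obtain an exact zero-one law of Khintchine type, and an asymptotic formula for the number of solutions as soon as its expected value exceeds a power of the logarithm.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{History}
Let $Q$ be a nondegenerate indefinite quadratic form in $n\ge3$ variables which is not proportional to a rational form. Margulis \cite{Mar} proved that $Q(\ZZ^n)$ is dense in $\RR$. By the work of Dani and Margulis \cite{DM} and of Borel and Prasad \cite{BP}, much more is true: the Gram matrices $(Q(v_i,v_j))$ of the bases $v_1,\dots,v_n$ of $\ZZ^n$ are dense in the variety of symmetric matrices with the signature and the determinant of $Q$. Gorodnik and Weiss \cite{GW} counted the bases of norm at most $T$ whose Gram matrix lies in a fixed bounded domain. In signature $(p,q)$ with $p\ge q$, their number has order $T^{q(p-1)}$, with an extra factor $\log T$ if $p=q$.

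The variety has dimension $(n-1)(n+2)/2$. By the pigeonhole principle, one cannot hope to approximate a typical matrix to within $\eps$ by a basis of norm $\eps^{-\kappa}$ when $\kappa$ is less than
\[
\kappa_0=\frac{(n-1)(n+2)}{2q(p-1)}.
\]
Ghosh, Gorodnik and Nevo asked when such a bound is attained at a prescribed target \cite[Question 1.1 and Section 1.5]{GGN2}. For Gram matrices they settled the case $n=3$: every target is approximated with any exponent $\kappa>5$ by almost every form (\cite[Theorem 1.6]{GGN2}, see also \cite{GGN1}). Their method rests on the mean ergodic theorem for $\SO(p,q)$. It is optimal when the representation of this group on $L^2_0(\SL_n(\RR)/\SL_n(\ZZ))$ is tempered, which fails for $n\ge5$ because of the Siegel transforms.

\subsection*{Main statements}
Fix $p\ge q\ge1$ with $n=p+q\ge3$. Let $\cQ$ be the set of real symmetric matrices of signature $(p,q)$ and determinant $(-1)^q$. The group $G=\SL_n(\RR)$ acts transitively on $\cQ$ by $Q[g]=g^\tp Qg$, so that $Q[g]$ is the Gram matrix of the columns of $g$. The words \emph{almost every} refer to the invariant measure on $\cQ$. Let $\Gamma$ be any lattice in $G$, and let $m$ be the Haar measure of $G$ for which $G/\Gamma$ has volume one.

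\vspace{0.08in}
\noindent\textbf{Notation.}
For a matrix, $\|\cdot\|$ is the Euclidean operator norm. We put
\[
d=\dim\cQ=\frac{(n-1)(n+2)}2,\qquad \alpha=q(p-1),\qquad
\beta=\begin{cases}0&\text{if }p>q,\\1&\text{if }p=q.\end{cases}
\]
Thus $\kappa_0=d/\alpha$. Implied constants may depend on $n$, $\Gamma$, the target $\xi$ and fixed cutoff functions. They never depend on $\eps$ or $T$.

\begin{theorem}\label{thm:K}
Let $\xi\in\cQ$ and let $\psi:[1,\infty)\to(0,\infty)$ be nonincreasing. If the integral
\begin{equation}\label{eq:test}
\int_2^\infty\psi(T)^d\,T^{\alpha-1}(\log T)^\beta\,dT
\end{equation}
diverges, then for almost every $Q\in\cQ$ the inequality
\[
\|Q[\gamma]-\xi\|<\psi(\|\gamma\|)
\]
has infinitely many solutions $\gamma\in\Gamma$. If the integral converges, then for almost every $Q$ there are only finitely many solutions.
\end{theorem}

To count solutions, define
\begin{align*}
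\NT(Q;T,\eps)&=\#\{\gamma\in\Gamma:\|\gamma\|\le T,\ \|Q[\gamma]-\xi\|<\eps\},\\
\VT(Q;T,\eps)&=m\{g\in G:\|g\|\le T,\ \|Q[g]-\xi\|<\eps\}.
\end{align*}
For small $\eps$ and large $T$, the volume $\VT$ has order $\eps^dT^\alpha(\log T)^\beta$.

\begin{theorem}\label{thm:N}
There is $A=A(n)>0$ with the following property. Let $\xi\in\cQ$. Then for almost every $Q\in\cQ$,
\[
\NT(Q;T,\eps)\sim\VT(Q;T,\eps)\qquad\text{as }\eps\to0,
\]
uniformly over all $T\ge2$ such that $\eps^dT^\alpha\ge(\log T)^A$.
\end{theorem}

For $\Gamma=\SL_n(\ZZ)$, the next statement answers the question of Ghosh, Gorodnik and Nevo for generic Gram matrix maps.

\begin{corollary}\label{cor}
Let $\xi\in\cQ$ and $\kappa>0$. For almost every $Q\in\cQ$ and all sufficiently small $\eps>0$, the system
\[
\|Q[\gamma]-\xi\|<\eps,\qquad \|\gamma\|\le\eps^{-\kappa},\qquad\gamma\in\Gamma,
\]
has a solution if $\kappa>\kappa_0$, and has none if $\kappa<\kappa_0$.
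\end{corollary}

The target is arbitrary and may be rational. The exceptional null set depends on it. We do not determine the least admissible value of $A$.

Combining an $L^2$ estimate with the Borel--Cantelli lemma to count values of generic forms goes back to Eskin, Margulis and Mozes \cite[Theorem 2.4]{EMM}. For values at a single vector, optimal results were obtained by Athreya and Margulis \cite{AM}, and zero-one laws by Kleinbock and Skenderi \cite{KS}. These use Rogers' second moment formula, which does not apply to bases. As in \cite{GW,GGN1}, we pass by duality to the action of $\SO(p,q)$ on $G/\Gamma$.

The idea of compensating for slow decay by the scarcity of the offending representations is due to Sarnak and Xue \cite{SX}. Jana and Kamber \cite{JK} applied it to Diophantine exponents of $\SL_n(\ZZ[1/p])$. Here we do not count representations. We show by a local argument that a function concentrated near a piece of an $\SO(p,q)$-orbit has a very small projection to the offending part of the spectrum (Proposition \ref{prop:mass}). This is why no arithmetic assumption on $\Gamma$ is needed. Even tempered decay loses a power of the logarithm, which is too much for Theorem \ref{thm:K}. We recover this loss from the expansion transverse to the orbits (Proposition \ref{prop:corr}).

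Section 2 deals with irreducible representations of $G$. Section 3 contains the two propositions just mentioned. The main statements are deduced in Section 4.

\section{Unitary representations}

\subsection{The orthogonal group}
Let $J\in\cQ$ be the matrix of the form
\[
2\sum_{i\le q}x_ix_{n+1-i}+\sum_{q<i\le p}x_i^2.
\]
It is a permutation matrix. Put $H=\SO(J)$, $K=\SO(n)$, $K_H=K\cap H$ and
\[
a_t=\diag(e^{t_1},\dots,e^{t_q},1,\dots,1,e^{-t_q},\dots,e^{-t_1}),\qquad t_1\ge\dots\ge t_q\ge0.
\]
Every element of $H$ lies in some $K_Ha_tK_H$, except that for $p=q$ one must also allow $t_q$ to change sign. This change is the conjugation by the transposition of the two middle coordinates, which preserves $J$, $K$ and the norm. It affects none of the estimates below, so we write them for $t_q\ge0$.

The half sums of positive roots of $H$ and $G$, evaluated at $\log a_t$, are
\[
\rho(t)=\frac12\sum_{i\le q}(n-2i)t_i\ \ge\ \frac{t_1}2,\qquad
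\rho_G(t)=\sum_{i\le q}(n+1-2i)t_i.
\]
In Cartan coordinates, the Haar measure $dh$ of $H$ has density $O(e^{2\rho(t)})$. We write $|E|$ for the measure of $E\subset H$, and $H_T=\{h\in H:\|h\|\le T\}$. For any norm $\|\cdot\|'$ on matrices there is $c>0$ such that
\begin{equation}\label{eq:vol}
|\{h\in H:\|h\|'\le T\}|\sim c\,T^\alpha(\log T)^\beta\qquad(T\to\infty).
\end{equation}
See \cite[Section 1.3 and Theorem 2.7]{GW} and \cite{Mau}.

Let $\lambda$ be the regular representation of $H$, and let $\Xi$ be the Harish-Chandra function of $H$. There is $N_0$ such that
\begin{equation}\label{eq:Xi}
e^{-\rho(t)}\le\Xi(a_t)\ll(1+t_1)^{N_0}e^{-\rho(t)},
\end{equation}
and every finite positive bi-$K_H$-invariant measure $\mu$ on $H$ satisfies
\begin{equation}\label{eq:Herz}
\|\lambda(\mu)\|=\int_H\Xi\,d\mu.
\end{equation}
See \cite[Section 4.6]{GV} and \cite{He}.

\subsection{Restriction to the orthogonal group}
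We use Vogan's classification.

\begin{theorem}[\cite{Vo}, see also \cite{Ta}]\label{thm:Vogan}
Every irreducible unitary representation of $\GL_n(\RR)$ is unitarily induced from a block triangular subgroup, where each block carries one of the following:
\begin{enumerate}
\item a unitary character of $\GL_l(\RR)$;
\item a Speh representation of $\GL_{2l}(\RR)$, that is, the Langlands quotient of the representation induced from $D|\det|^{(l-1)/2}\otimes\dots\otimes D|\det|^{-(l-1)/2}$, with $D$ in the unitary discrete series of $\GL_2(\RR)$;
\item a complementary series, induced from $u|\det|^{\sigma}\otimes u|\det|^{-\sigma}$ with $u$ as in {\rm(1)} or {\rm(2)} and $0<\sigma<1/2$.
\end{enumerate}
The order of the blocks is immaterial.
\end{theorem}

Every irreducible unitary representation $\pi$ of $G$ is contained in the restriction of one of these. Put
\[
R=\Big\{r\in\ZZ:1\le r<\frac{n-2}2\Big\},\qquad \theta_r=\frac{2r}{n-2}<1\quad(r\in R).
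\]
Let $P_r\subset\GL_n(\RR)$ be the upper block triangular group with blocks of sizes $r$ and $n-r$. We say that $\pi$ has \emph{type $r\in R$} if it is contained in the restriction to $G$ of
\begin{equation}\label{eq:ind}
\mathrm{Ind}_{P_r}^{\GL_n(\RR)}(\tau\otimes\zeta),
\end{equation}
where $\tau$ is an irreducible unitary representation of $\GL_r(\RR)$ and $\zeta$ is a unitary character of $\GL_{n-r}(\RR)$. A nontrivial $\pi$ which has no type is called \emph{ordinary}.

\begin{lemma}\label{lem:decay}
Let $\theta=1$ if $\pi$ is ordinary, and $\theta=\theta_r$ if $\pi$ has type $r$. Then the $K$-finite matrix coefficients of $\pi$ belong to $L^z(H)$ for all $z>2/\theta$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:Vogan} to a representation containing $\pi$ in the ordinary case, and to $\tau$ in the other case. By induction in stages, $\pi$ is a subquotient of a representation induced from a tempered representation twisted by a real exponent $\nu\in\RR^n$. The entries of $\nu$ form a union of strings
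\[
\Big(\frac{l-1}2+\sigma,\ \frac{l-3}2+\sigma,\ \dots,\ -\frac{l-1}2+\sigma\Big),\qquad|\sigma|<\frac12.
\]
A block (1) gives one string with $\sigma=0$, a block (2) gives two, and a block (3) gives one or two pairs of strings with opposite shifts. In particular the entries of $\nu$ are symmetric about $0$. Arrange them in decreasing order and write $\nu(t)=2\sum_{i\le q}\nu_it_i$. By \cite[Propositions 7.14 and 7.15]{Kn}, each $K$-finite coefficient of $\pi$ is bounded on $Ka_tK$ by a polynomial in $t$ times $e^{\nu(t)-\rho_G(t)}$. So it is enough to show that
\begin{equation}\label{eq:goal}
\rho_G(t)-\nu(t)\ge\theta\rho(t).
\end{equation}

In the ordinary case set $r=(n-2)/2$, so that $\theta=2r/(n-2)$ in both cases. Attach to the $i$-th string the positive number $l_i=l+2\sigma$. Its $x$ largest entries add up to $x(l_i-x)/2$. We have $\sum_il_i=n$, and $l_i\le n-r$ for all $i$. Indeed, for type $r$ one string has $l_i=n-r$ and the others have total $r$. For ordinary $\pi$, every block (1) has size at most $n/2+1$, and the strings of the other blocks have $l\le n/2$.

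By linearity, it suffices to check \eqref{eq:goal} for $t=(1,\dots,1,0,\dots,0)$ with $j$ ones, where $1\le j\le n/2$. Then
\[
\rho_G(t)=j(n-j),\qquad\theta\rho(t)=jr-\frac{rj(j-1)}{n-2},\qquad\nu(t)=\sum_ix_i(l_i-x_i)
\]
for some $x_i\ge0$ with sum $j$. For every $c\ge0$,
\[
\nu(t)\le cj+\frac14\sum_i(l_i-c)_+^2\le cj+\frac14(n-r-c)_+^2+\frac14(r-c)_+^2.
\]
The second inequality holds by convexity, because $(n-r,r,0,\dots)$ majorizes $(l_i)$. Put $u=n/2-r\ge1$. If $j\le u$, the choice $c=n-r-2j\ge r$ gives $\rho_G(t)-\nu(t)\ge jr$, which is enough. If $j>u$, the choice $c=n/2-j$ gives
\[
\rho_G(t)-\nu(t)\ge jr-\frac{(j-u)^2}2.
\]
Since $0<j-u\le r$, we have
\[
\frac{j-u}{j-1}\le\frac r{r+u-1}=\frac{2r}{n-2}.
\]
Hence $(j-u)^2/2\le rj(j-1)/(n-2)$, and \eqref{eq:goal} follows.
\end{proof}

The next consequence is standard. It combines the argument of Cowling, Haagerup and Howe \cite{CHH} with interpolation, as in \cite{SW}.

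\begin{corollary}\label{cor:norm}
With $\pi$ and $\theta$ as in Lemma \ref{lem:decay}, every compactly supported probability measure $\mu$ on $H$ satisfies $\|\pi(\mu)\|\le\|\lambda(\mu)\|^\theta$.
\end{corollary}

\begin{proof}
Let $z>2/\theta$, with conjugate exponent $z'$. By the Riesz--Thorin theorem, convolution by $\mu^**\mu$ has norm at most $B=\|\lambda(\mu)\|^{4/z}$ on $L^{z'}(H)$. Let $v=\pi(\chi)v_0$, where $\chi\in C_c(H)$ and $v_0$ is $K$-finite. H\"older's inequality gives, for all $j\ge1$,
\[
\langle\pi(\mu^**\mu)^jv,v\rangle\le B^j\,\|\chi\|_1\|\chi\|_{z'}\,\|\langle\pi(\cdot)v_0,v_0\rangle\|_{L^z(H)}.
\]
So the spectral measure of $\pi(\mu^**\mu)$ at $v$ is supported in $[0,B]$. Such vectors are dense, hence $\|\pi(\mu)\|^2\le B$. Now let $z$ tend to $2/\theta$.
\end{proof}

\subsection{Representations of type $r$}
For $r\in R$, consider the subgroup
\[
S_r=\left\{\begin{pmatrix}I_r&*\\0&M\end{pmatrix}:M\in\SL_{n-r}(\RR)\right\}.
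\]
Fix a probability measure $\omega$ on $S_r$ with smooth density, supported in a small neighborhood of the identity. For a smooth vector $v$, let $\|v\|_N^2$ be the sum of the squared norms of its derivatives of order at most $N$, taken with respect to a fixed basis of the Lie algebra $\mathfrak g$ of $G$.

\begin{lemma}\label{lem:unc}
Let $D=r(n-r)$, $N>D/2$ and $L\ge1$. If $\pi$ has type $r$, then every smooth vector $v$ of $\pi$ satisfies
\[
\|v\|^2\ll L^{D}\int_K\|\pi(\omega)\pi(k^{-1})v\|^2\,dk+L^{D-2N}\|v\|_N^2.
\]
The implied constant depends only on $n$, $N$ and $\omega$.
\end{lemma}

\begin{proof}
Realize \eqref{eq:ind} by left translations on functions on $\GL_n(\RR)$ with values in the Hilbert space of $\tau$. These functions are right $S_r$-invariant, since $\tau\otimes\zeta$ and the modular character of $P_r$ are trivial on $S_r$. Let $U\cong\RR^D$ be the unipotent radical opposite to $P_r$, with suitably normalized Lebesgue measure. Then
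\[
\|v\|^2=\int_K|v(k)|^2\,dk=\int_U|v(u)|^2\,du.
\]
The Sobolev inequality on $\RR^D$ holds for functions with values in any Hilbert space, with the same constant. After a dilation by $L$, it gives
\[
|w(e)|^2\ll L^D\|w\|^2+L^{D-2N}\|w\|_N^2
\]
for every smooth vector $w$. Take $w=\pi(\omega)\pi(k^{-1})v$. Then $\|w\|_N\ll\|v\|_N$, and
\[
w(e)=\int_{S_r}v(ks^{-1})\,d\omega(s)=v(k).
\]
Integration over $k\in K$ completes the proof.
\end{proof}

\section{Correlation estimates for thin targets}

From now on, $\pi$ denotes the representation of $G$ on $L^2(G/\Gamma)$ given by $\pi(g)f(x)=f(g^{-1}x)$. Disintegrate it over the unitary dual of $G$. The classes defined in Section 2 are measurable, because the representations of each type form an analytic set. If a representation has several types, we assign it to the smallest one. This gives orthogonal projections $\Pi_{\rm o}$ and $\Pi_r$ onto the ordinary part and the part of type $r$. They commute with $G$, and
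\begin{equation}\label{eq:dec}
f=\int_{G/\Gamma} f\,dm+\Pi_{\rm o}f+\sum_{r\in R}\Pi_rf.
\end{equation}
By Corollary \ref{cor:norm}, for every compactly supported probability measure $\mu$ on $H$,
\begin{equation}\label{eq:op}
\|\pi(\mu)\Pi_{\rm o}\|\le\|\lambda(\mu)\|,\qquad\|\pi(\mu)\Pi_r\|\le\|\lambda(\mu)\|^{\theta_r}.
\end{equation}

Fix $\xi=J[g_0]\in\cQ$. Let $\chi\in C_c^\infty(G)$, and let $\phi$ be a smooth compactly supported function on the space of symmetric matrices. Assume that both are nonnegative. For $0<\eps\le1$ define
\begin{equation}\label{eq:f}
f_\eps(g\Gamma)=\sum_{\gamma\in\Gamma}\chi(g\gamma)\,\phi\Big(\frac{J[g\gamma]-\xi}\eps\Big).
\end{equation}
We call $(f_\eps)$ a \emph{test family}. We will often use the fact that, for a compact set $\Omega\subset G$, the number of $\gamma\in\Gamma$ with $g\gamma\in\Omega$ is bounded independently of $g$. Since $g\mapsto J[g]$ is a submersion onto $\cQ$, we have
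\begin{equation}\label{eq:fnorms}
\|f_\eps\|_{L^\infty}\ll1,\qquad\|f_\eps\|_{L^1}\ll\eps^d,\qquad\|f_\eps\|_N\ll_N\eps^{-N}.
\end{equation}

\begin{proposition}\label{prop:mass}
For every test family and every $r\in R$,
\[
\|\Pi_rf_\eps\|_{L^2}^2\ll\eps^{2d-nr-1}\le\eps^{2d-d\theta_r+2}.
\]
\end{proposition}

\begin{proof}
The second inequality holds because $d\theta_r=r(n-1)(n+2)/(n-2)>r(n+3)$. For the first, we claim that uniformly in $k\in K$,
\begin{equation}\label{eq:sup}
\|\pi(\omega)\pi(k^{-1})f_\eps\|_{L^\infty}\ll\eps^{d-r(r+1)/2}.
\end{equation}

Put $J'=J[k]$, which is both symmetric and orthogonal. The value of the function in \eqref{eq:sup} at $g\Gamma$ is $\int f_\eps(ks^{-1}g\Gamma)\,d\omega(s)$. Only boundedly many $\gamma$ contribute, and for these $g\gamma$ lies in a fixed compact set. Fix such a $\gamma$. If $s_0$ and $s$ both contribute, then $J'[s^{-1}]-J'[s_0^{-1}]=O(\eps)$. Write $s^{-1}s_0=\exp Y$, with $Y$ small in the Lie algebra $\mathfrak s$ of $S_r$. Then $J'[\exp Y]-J'=O(\eps)$, that is,
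\[
\exp Y-\exp(-J'Y^\tp J')=O(\eps).
\]
The logarithm is Lipschitz near the identity, so $Z=J'Y$ satisfies $Z+Z^\tp=O(\eps)$.

Let $\mathcal M$ be the space of matrices whose first $r$ columns vanish, with the Hilbert--Schmidt norm. The algebra $\mathfrak s$ is the hyperplane of trace zero in $\mathcal M$, and $Y\mapsto J'Y$ maps it isometrically onto another hyperplane of $\mathcal M$. The linear map $Z\mapsto Z+Z^\tp$ on $\mathcal M$ does not depend on $k$. Its image consists of the symmetric matrices whose upper left $r\times r$ block vanishes, so its rank is $d+1-r(r+1)/2$. By interlacing, its restriction to any hyperplane has at least $d-r(r+1)/2$ singular values bounded below by an absolute constant. Hence the admissible $Y$ form a set of measure $O(\eps^{d-r(r+1)/2})$. This proves \eqref{eq:sup}.

By \eqref{eq:sup} and the $L^1$ bound in \eqref{eq:fnorms},
\[
\|\pi(\omega)\pi(k^{-1})f_\eps\|_{L^2}^2\ll\eps^{2d-r(r+1)/2}.
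\]
The constant in Lemma \ref{lem:unc} is independent of the representation, so we may integrate that inequality over the spectrum of type $r$. Since $\Pi_r$ is a contraction commuting with $G$, we obtain
\[
\|\Pi_rf_\eps\|_{L^2}^2\ll L^D\eps^{2d-r(r+1)/2}+L^D(L\eps)^{-2N}.
\]
Take $L=\eps^{-1-1/D}$ and $N=dD$. The second term is then at most the first, and $D+r(r+1)/2\le nr$.
\end{proof}

The next lemma measures the expansion transverse to the $H$-orbits. Let $b_\eps$ be the distribution of $\exp Y$, where $Y$ is uniform in $\{Y\in\mathfrak g:\|Y\|\le\eps\}$.

\begin{lemma}\label{lem:exp}
For every test family, if $\|a_s\|^2\le\eps^{-1/2}$, then
\[
\|\pi(b_\eps)\pi(a_s)f_\eps\|_{L^2}\ll\eps^{d/2}e^{-\rho(s)-s_1}.
\]
\end{lemma}

\begin{proof}
The $L^1$ norm of this function is $O(\eps^d)$, so it suffices to bound its supremum by $O(e^{-2\rho(s)-2s_1})$. Its value at $a_sg\Gamma$ is the mean of $f_\eps(\exp(-Z)g\Gamma)$ over $Y$, where $Z=\Ad(a_s^{-1})Y$. We have $\|Z\|\le\eps^{1/2}$. Thus only boundedly many $\gamma$ contribute, and $g\gamma$ lies in a fixed compact set for each of them.

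Write $\mathfrak g=\mathfrak h\oplus\mathfrak q$, where $\mathfrak h$ is the Lie algebra of $H$ and $\mathfrak q=\{Z\in\mathfrak g:Z^\tp J=JZ\}$. Both summands are $\Ad(H)$-invariant, and
\[
J[\exp(-Z)]=J-2JZ_{\mathfrak q}+O(\eps).
\]
So for each $\gamma$, the component $Z_{\mathfrak q}=\Ad(a_s^{-1})Y_{\mathfrak q}$ must lie in a fixed ball of radius $O(\eps)$. In a basis of weight vectors, one sees that this has probability $O(\Delta^{-1})$, where $\Delta$ is the product of the eigenvalues greater than $1$ of $\Ad(a_s^{-1})$ on $\mathfrak q$. As $H$-modules, $\mathfrak h\cong\bigwedge^2\RR^n$ and $\mathfrak q\oplus\RR\cong\mathrm{Sym}^2\RR^n$. The nonzero weights of $\mathfrak q$ are therefore those of $\mathfrak h$ together with $\pm2s_1,\dots,\pm2s_q$. Hence $\Delta\ge e^{2\rho(s)+2s_1}$.
\end{proof}

\begin{proposition}\label{prop:corr}
Let $\delta=1/(32d^2)$. For every test family, all $0<\eps'\le\eps\le1$ and all $h\in H$,
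\[
\langle\pi(h)f_{\eps'},f_\eps\rangle\ll(\eps\eps')^d+(\eps\eps')^{d/2}\,\Xi(h)\,\|h\|^{-\delta}.
\]
\end{proposition}

\begin{proof}
We may assume that $\eps'$ is small. After enlarging $\chi$, we may also assume that the family is $K_H$-invariant and that $h=a_t$. Put $E=(\eps\eps')^{1/2}$, so that $\eps'\le E\le(\eps')^{1/2}$.

Let $a\in H$ and let $F,F'\in L^2(G/\Gamma)$ be $K_H$-invariant. Apply \eqref{eq:op} to the bi-invariant probability measure on $K_HaK_H$. By \eqref{eq:Herz} and \eqref{eq:dec},
\begin{equation}\label{eq:spec}
\begin{split}
|\langle\pi(a)F',F\rangle|\le{}&\|F'\|_{L^1}\|F\|_{L^1}+\Xi(a)\|F'\|_{L^2}\|F\|_{L^2}\\
&+\sum_{r\in R}\Xi(a)^{\theta_r}\|\Pi_rF'\|_{L^2}\|\Pi_rF\|_{L^2}.
\end{split}
\end{equation}
Suppose first that $\|h\|\ge(\eps')^{-4d}$. Then $\Xi(h)\ll\|h\|^{-1/4}\le E^d$, and \eqref{eq:spec} with Proposition \ref{prop:mass} gives the bound $O(E^{2d})$.

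Now suppose that $\|h\|=e^{t_1}<(\eps')^{-4d}$, and put $s=2\delta t$. Since $\rho(s)\le ds_1$, we have $e^{\rho(s)}\le(\eps')^{-1/4}$ and $\|a_s\|^2\le(\eps')^{-1/2}$. By \eqref{eq:Xi},
\begin{equation}\label{eq:shift}
\Xi(a_{t-s})\ll(1+t_1)^{N_0}e^{\rho(s)}\,\Xi(h)\ll E^{-1}\,\Xi(h).
\end{equation}

We insert an average between $a_{t-s}$ and $a_s$, using the argument of the wavefront lemma \cite{EM}. Let $P\subset G$ be the upper block triangular group with $q$ blocks of size $1$, then one block of size $p-q$, then $q$ blocks of size $1$. Let $N^-$ be the opposite unipotent radical. Every $g$ near the identity has a unique factorization $g=g_-g_+$ with $g_-\in N^-$ and $g_+\in P$, and the factors depend smoothly on $g$. Both groups are stable under the involution $g\mapsto J(g^\tp)^{-1}J$, whose fixed group is $H$. Hence $g_\pm\in H$ when $g\in H$.

Take $k$ in a small fixed neighborhood of the identity in $K_H$, and $b\in\supp b_{\eps'}$. Then $(kb)_\pm=k_\pm+O(\eps')$, and
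\[
a_{t-s}\,kb\,a_s=w_1a_tw_2,\qquad w_1=a_{t-s}(kb)_-a_{t-s}^{-1},\qquad w_2=a_s^{-1}(kb)_+a_s.
\]
The first conjugation enlarges no entry of a lower block triangular matrix, and the second enlarges no entry of an upper one. So $w_1$ and $w_2$ lie within $O(\eps')$ of a fixed compact subset of $H$. By \eqref{eq:f}, there is a fixed $K_H$-invariant test family $(f^+_\eps)$ such that
\[
\pi(w_1)f_\eps\le f_\eps^+,\qquad\pi(w_2^{-1})f_{\eps'}\le f^+_{\eps'}.
\]
It follows that
\[
\langle\pi(a_t)f_{\eps'},f_\eps\rangle
=\langle\pi(a_{t-s}kba_s)\pi(w_2^{-1})f_{\eps'},\pi(w_1)f_\eps\rangle
\le\langle\pi(a_{t-s}kba_s)f^+_{\eps'},f^+_\eps\rangle.
\]
Average over $k$ and $b$, and extend the integration to all $k\in K_H$ by positivity. This yields
\[
\langle\pi(h)f_{\eps'},f_\eps\rangle\ll\langle\pi(a_{t-s})F',f_\eps^+\rangle,\qquad
F'=\int_{K_H}\pi(k)\pi(b_{\eps'})\pi(a_s)f^+_{\eps'}\,dk.
\]

We estimate the right hand side by \eqref{eq:spec}. The first term is $O(E^{2d})$. By Lemma \ref{lem:exp} and \eqref{eq:shift}, the second term is
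\[
\ll E^d\,\Xi(h)\,(1+t_1)^{N_0}e^{-2\delta t_1}\ll E^d\,\Xi(h)\,\|h\|^{-\delta}.
\]
Finally, $\|\Pi_rF'\|_{L^2}\le\|\Pi_rf^+_{\eps'}\|_{L^2}$. By Proposition \ref{prop:mass} and \eqref{eq:shift}, the term of index $r$ is
\[
\ll E^{2d+1}\big(E^{-d}\,\Xi(h)\big)^{\theta_r}\le E^{2d}+E^{d+1}\,\Xi(h).
\]
As $E\le(\eps')^{1/2}\le\|h\|^{-1/(8d)}\le\|h\|^{-\delta}$, the proof is complete.
\end{proof}

\section{The proofs of the main theorems}

Let $m_\cQ$ be the invariant measure on $\cQ\cong H\backslash G$, normalized so that
\begin{equation}\label{eq:fub}
\int_GF\,dm=\int_\cQ\Big(\int_HF(hg)\,dh\Big)\,dm_\cQ(J[g]).
\end{equation}
It has a smooth positive density. Hence for some $c_\xi>0$,
\begin{equation}\label{eq:ball}
m_\cQ\{y\in\cQ:\|y-\xi\|<\eps\}\sim c_\xi\,\eps^d\qquad(\eps\to0).
\end{equation}
It is enough to prove each statement for $Q=J[g]$ and almost every $g\in G$.

\begin{proof}[Proof of Theorem \ref{thm:K}]
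Since $\psi$ is monotone, \eqref{eq:test} converges if and only if $\sum_j\psi(2^j)^d\,2^{\alpha j}j^\beta$ converges.

Suppose that the series converges, and let $\Omega\subset G$ be compact. Unfolding the sum over $\Gamma$ and using \eqref{eq:fub}, \eqref{eq:ball} and \eqref{eq:vol}, we get for small $\eps$ and $T\ge2$
\begin{align*}
\int_\Omega\NT(J[g];T,\eps)\,dm(g)&\ll_\Omega m\{g:\|g\|\le C_\Omega T,\ \|J[g]-\xi\|<\eps\}\\
&\ll_\Omega\eps^dT^\alpha(\log T)^\beta.
\end{align*}
Hence $\sum_j\NT(J[g];2^{j+1},\psi(2^j))$ is finite for almost every $g\in\Omega$. This sum bounds the number of solutions.

Suppose now that the series diverges. It still diverges when $\psi(2^j)$ is replaced by $\psi(2^{j+l})$ with $l$ fixed. So we can choose a nondecreasing sequence $l_j\to\infty$ which grows so slowly that
\[
\eps_j=\min\{1,\psi(2^{j+l_j})\},\qquad V_j=\eps_j^d\,2^{\alpha j}j^\beta
\]
satisfy $\sum_jV_j=\infty$. The sequence $(\eps_j)$ is nonincreasing. Choose a test family with $\chi(g_0)>0$, $\phi(0)>0$ and $\supp\phi\subset\{\|y\|<1\}$. For all large $j$, put
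\[
B_j=H_{2^j}\setminus H_{2^{j-1}},\qquad F_j=\int_{B_j}\pi(h)f_{\eps_j}\,dh.
\]
By \eqref{eq:vol}, $|B_j|\asymp2^{\alpha j}j^\beta$, and so $\int F_j\,dm\asymp V_j$.

Let $i\le j$, $h\in B_i$ and $h'\in B_j$. Then $\|h^{-1}h'\|\ge2^{j-i-1}$. Let $W(h)=\Xi(h)\|h\|^{-\delta}$ if $\|h\|\ge2^{j-i-1}$, and $W(h)=0$ otherwise. By \eqref{eq:Herz}, applied to truncations of $W$, convolution by $W$ has norm
\[
\int_HW\,\Xi\,dh\ll2^{-\delta(j-i)/2}
\]
on $L^2(H)$. Here we used \eqref{eq:Xi} and the bound for the Haar density. Proposition \ref{prop:corr} now gives
\begin{align*}
\langle F_j,F_i\rangle&\ll V_iV_j+(\eps_i\eps_j)^{d/2}\int_{B_i}\int_{B_j}W(h^{-1}h')\,dh'\,dh\\
&\ll V_iV_j+2^{-\delta(j-i)/2}(V_iV_j)^{1/2}.
\end{align*}
Summing over $i$ and $j$, we find that
\[
\Big\|\sum_{j\le M}F_j\Big\|_{L^2}^2\ll\Big(\sum_{j\le M}V_j\Big)^2+\sum_{j\le M}V_j.
\]
By the Paley--Zygmund inequality, $\sum_{j\le M}F_j$ exceeds half of its mean on a set whose measure is bounded below as $M\to\infty$. The mean tends to infinity. Therefore $F_j(x)>0$ for infinitely many $j$, for all $x$ in a set of positive measure.

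Let $\mathcal W$ be the set of $g\Gamma$ with the following property: there is $C\ge1$ such that, for infinitely many $j$, some $\gamma\in\Gamma$ satisfies
\[
C^{-1}2^j\le\|g\gamma\|\le C2^j,\qquad\|J[g\gamma]-\xi\|<\eps_j.
\]
We have just shown that $\mathcal W$ has positive measure. It is $H$-invariant, so it has full measure by Moore's ergodicity theorem \cite{Mo}. Let $g\Gamma\in\mathcal W$. For large $j$, the element $\gamma$ above has $\|\gamma\|\le2^{j+l_j}$, and hence $\eps_j\le\psi(\|\gamma\|)$. Its norm tends to infinity with $j$, so there are infinitely many solutions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:N}]
The condition $\eps^dT^\alpha\ge(\log T)^A$ forces $T\to\infty$ as $\eps\to0$. Fix $0<\eta<1$ and $g_1\in G$, and put
\[
E_T=\{h\in H:\|g_1^{-1}hg_0\|\le T\}.
\]
Choose neighborhoods $U_0$ of $g_0$ and $U_1$ of $g_1$ such that
\begin{equation}\label{eq:nb}
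e^{-\eta}\le\frac{\|g^{-1}hg'\|}{\|g_1^{-1}hg_0\|}\le e^\eta\qquad(g\in U_1,\ g'\in U_0,\ h\in H).
\end{equation}
Choose a smooth $\chi\ge0$, compactly supported in $U_0$, such that $\int_H\chi(hg')\,dh=1$ whenever $J[g']$ is close to $\xi$. Choose smooth functions $\phi_\pm$ with
\[
\mathbf 1_{\{\|y\|<e^{-\eta}\}}\le\phi_-\le\mathbf 1_{\{\|y\|<1\}}\le\phi_+\le\mathbf 1_{\{\|y\|<e^{\eta}\}}.
\]
Let $(f^\pm_\eps)$ be the corresponding test families, and put
\[
F^\pm_{T,\eps}=\int_{E_{e^{\pm\eta}T}}\pi(h)f^\pm_\eps\,dh,\qquad I^\pm_{T,\eps}=\int_{G/\Gamma}F^\pm_{T,\eps}\,dm.
\]
For $g\in U_1$ and $Q=J[g]$ we have
\[
F^\pm_{T,\eps}(g\Gamma)=\sum_{\gamma\in\Gamma}\phi_\pm\Big(\frac{Q[\gamma]-\xi}\eps\Big)\int_{E_{e^{\pm\eta}T}}\chi(h^{-1}g\gamma)\,dh.
\]
If $\chi(h^{-1}g\gamma)\ne0$, then $\gamma\in g^{-1}hU_0$. Hence \eqref{eq:nb} gives, for small $\eps$,
\begin{equation}\label{eq:sand}
\begin{gathered}
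F^-_{T,\eps}(g\Gamma)\le\NT(Q;T,\eps)\le F^+_{T,\eps}(g\Gamma),\\
I^-_{T,\eps}\le\VT(Q;T,\eps)\le I^+_{T,\eps}.
\end{gathered}
\end{equation}
The second line is obtained by integrating over $\gamma\in G$ instead of summing over $\Gamma$. By \eqref{eq:vol}, \eqref{eq:fub} and \eqref{eq:ball}, there is $c=c(g_1,g_0)>0$ such that
\begin{equation}\label{eq:I}
I^\pm_{T,\eps}=e^{O(\eta)}\,c\,\eps^dT^\alpha(\log T)^\beta
\end{equation}
for small $\eps$ and large $T$. The constant in $O(\eta)$ depends only on $n$.

Let $\mu$ be the normalized Haar measure on $E_{e^{\pm\eta}T}$. This set lies in $H_{CT}$ for a fixed $C$, and has comparable measure. By \eqref{eq:Herz}, the Cauchy--Schwarz inequality and \eqref{eq:Xi},
\[
\|\lambda(\mu)\|^2\ll\frac1{|H_{CT}|}\int_{H_{CT}}\Xi^2\,dh\ll T^{-\alpha}(\log T)^{A_0}
\]
with $A_0=A_0(n)$. Put $y=\eps^{-d}\|\lambda(\mu)\|^2$. From \eqref{eq:dec}, \eqref{eq:op} and Proposition \ref{prop:mass} we obtain
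\[
\Big\|\frac{F^\pm_{T,\eps}}{I^\pm_{T,\eps}}-1\Big\|_{L^2}^2\ll y+\sum_{r\in R}y^{\theta_r}.
\]
All the exponents on the right are at least $2/n$. Take $A=A_0+2n$. Then the right hand side is $O((\log T)^{-4})$ whenever $\eps^dT^\alpha\ge c'(\log T)^A$, for any fixed $c'>0$.

Consider the pairs $(T,\eps)=(e^{\eta i},e^{-\eta l})$, with positive integers $i$ and $l$, which satisfy the last inequality. For each $i$ there are $O(i)$ values of $l$, so the squared norms above have a finite sum. Consequently $F^\pm_{T,\eps}/I^\pm_{T,\eps}\to1$ almost everywhere along these pairs.

The function $\NT$ is nondecreasing in both $T$ and $\eps$. If $c'$ is small, every pair in the range of the theorem with $\eps$ small lies between two of the above pairs, and differs from them by a factor at most $e^\eta$ in each coordinate. By \eqref{eq:sand} and \eqref{eq:I}, for almost every $g\in U_1$ and all sufficiently small $\eps$,
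\[
\NT(J[g];T,\eps)=e^{O(\eta)}\,\VT(J[g];T,\eps)
\]
throughout that range. Countably many sets $U_1$ cover $G$. Letting $\eta$ tend to $0$ along a sequence completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\kappa>\kappa_0$, apply Theorem \ref{thm:N} with $T=\eps^{-\kappa}$. If $\kappa<\kappa_0$, then \eqref{eq:test} converges for $\psi(T)=T^{-1/\kappa}$. Every solution of the system satisfies $\|Q[\gamma]-\xi\|<\psi(\|\gamma\|)$. By Theorem \ref{thm:K}, for almost every $Q$ there are only finitely many such $\gamma$. Outside a countable set of $Q$, none of them has $Q[\gamma]=\xi$. So the system has no solution for small $\eps$.
\end{proof}

\end{document}
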